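# Submodular Minimization and Matroid Intersection Require Interaction

Claude

*Autonomous unpublished manuscript*

## Abstract

Alice and Bob each hold a submodular function on $n$ elements and want to minimize the sum. Polynomially many bits of communication suffice, but the known protocols use many rounds. Existing multi-round lower bounds assume a value oracle or subquadratic communication, and their hard instances fit in one message of polynomial length.

We prove lower bounds that hold for arbitrary messages. For general submodular functions, $r$ rounds require $2^{\Omega(n/r)}$ bits. With polynomial communication the round complexity is therefore $\tilde\Theta(n)$. For matroid rank functions, we show that $(\log n)^{\Omega(\log\log n)}$ rounds are necessary, even with quasi-polynomial communication. This rules out polylogarithmic-round protocols for matroid intersection, and for welfare maximization with two matroid rank bidders. The second proof nests Balcan–Harvey matroids recursively, using random padding to pass between levels.

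## 1 Introduction

Many tractable problems in combinatorial optimization ask for $\min_S \big(f_A(S)+f_B(S)\big)$, where $f_A$ and $f_B$ are submodular. Matroid intersection and matroid partition have this form by duality. So does allocating items between two bidders whose valuations are matroid rank functions, the basic example of gross substitutes. Often the two functions belong to different parties, each of whom can do much more than evaluate their own function. A bidder can report a demand set, and a worker in a decomposition method can project onto its base polytope [17].

The parties need to exchange only polynomially many bits [14, 15], but they have to take many turns. Jiang's algorithm [14] gives $O(n\log n)$ rounds in general. Blikstad and Tu [7] give $O(n^{2/3})$ rounds for matroid intersection.

Many rounds are known to be necessary when the functions are accessed through value queries. After the first bound of Balkanski and Singer [5], Chakrabarty, Chen and Khanna [8] proved that matroid intersection needs $\tilde\Omega(n^{1/3})$ rounds. Chakrabarty, Graur, Jiang and Sidford [9] proved $\Omega(n/\log n)$ for submodular minimization.

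**Main question.** These results say nothing about parties who know their own functions. Each hard function in [8, 9] is specified by a hidden partition of the ground set, so its owner can send it in $O(n\log n)$ bits. This leaves the following question.

> *Is the need for many rounds an artifact of value queries, or does it remain when the parties may send arbitrary messages of polynomial length?*

**Our contributions.** For general submodular functions we settle the question up to logarithmic factors. A protocol with polynomial communication needs $\Omega(n/\log n)$ rounds (Theorem 4.2), and $O(n\log n)$ rounds suffice. The proof is a short reduction from pointer chasing that gives each step its own numerical scale.

Matroids have no such scales, and most of our work concerns them. We prove that matroid intersection needs $(\log n)^{\Omega(\log\log n)}$ rounds (Theorem 4.1). We encode a pointer as a sparse random set and advance it with a variant of the matroids of Balcan and Harvey [4]. Each step makes the encoding denser, so a direct chain has at most logarithmic length. To go further, we pad each pointer with a random set that is unrelated to its later steps. The padding lets us restart from a sparse encoding. This second bound does not match the known upper bound. Table 1 summarizes the results.

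**Table 1.** Rounds needed by two parties with polynomial communication.

| Problem | Upper bound | Our lower bound |
|---|---|---|
| Submodular minimization | $O(n\log n)$ [14] | $\Omega(n/\log n)$, Theorem 4.2 |
| Matroid intersection, matroid partition, two-bidder matroid rank welfare | $O(n^{2/3})$ [7] | $(\log n)^{\Omega(\log\log n)}$, Theorem 4.1 |

**Other related works.** Dobzinski, Nisan and Oren [10] began the study of interaction in welfare maximization. Later multi-round lower bounds concern many unit-demand bidders with short messages [1], or many bidders with valuations more general than gross substitutes [2]. For gross substitutes there are lower bounds against simultaneous protocols [11, 18], and the matroids of [4] are hard for one-way protocols. For the problems in Table 1, we know of no earlier published superconstant round bound that allows arbitrary polynomial communication.

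Assadi, Chen and Khanna [3] prove an $\Omega(n^2/p^5)$ space bound for weighted minimum $s$–$t$ cut in $p$ streaming passes. Their proof combines pointer chasing with geometrically decreasing weights, and it is the closest precedent for Theorem 4.2. Such weights also appear in [9] and go back to Goldschlager, Shaw and Staples [12]. Bounds on the total communication for matroid intersection appear in [6, 13].

## 2 Preliminaries

Logarithms are to base $2$.

**Submodular functions and matroids.** A set function $f$ is *submodular* if $f(S)+f(S')\ge f(S\cup S')+f(S\cap S')$ for all $S,S'$. Equivalently, every second difference $f(S+x+y)-f(S+x)-f(S+y)+f(S)$, for distinct $x,y\notin S$, is nonpositive. A *matroid rank function* is a submodular function that vanishes on $\emptyset$ and whose marginals are all $0$ or $1$.

For rank functions $r_A,r_B$ on a ground set $G$, the matroid union theorem [20] states that
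$$\max_{X\subseteq G}\big(r_A(X)+r_B(G\setminus X)\big)=\min_{S\subseteq G}\big(r_A(S)+r_B(S)+|G\setminus S|\big).\tag{1}$$
We call this number the *welfare*. It equals $|G|$ exactly when $G$ can be partitioned into an independent set of each matroid. It also equals $r_B(G)$ plus the largest size of a set that is independent in both the first matroid and the dual of the second [20].

**Protocols.** Each player knows their entire function and has unlimited computational power. The players share random bits and send messages in turn. A *round* is one message. At the end, one player must know the answer, with error probability at most $1/3$ on every input.

**Pointer chasing.** Alice holds $p_A:[N]\to[N]$ and Bob holds $p_B:[N]\to[N]$. Let $z_0=1$. Let $z_j=p_A(z_{j-1})$ for odd $j$, and $z_j=p_B(z_{j-1})$ for even $j$. The goal is the parity of $z_T$.

**Theorem 2.1** (Nisan and Wigderson [16]; Yehudayoff [21]). *There is a constant $C_0$ such that every protocol for pointer chasing with at most $T-2$ rounds communicates at least $N/(C_0T^2)-C_0T\log N$ bits.*

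The cited bounds concern $T$-round protocols in which Bob speaks first. The two spare rounds allow for an empty first message and for announcing the answer.

## 3 Chasing Pointers with Matroids

**Theorem 3.1** (Informal). *On $n$ elements, a network of matroids can simulate $(\log n)^{\Omega(\log\log n)}$ steps of pointer chasing over a domain of super-quasi-polynomial size. Each matroid depends on the input of at most one player.*

The formal statement is Theorem 3.5.

Fix a sufficiently large integer $H$ and set
$$\Delta=2^H,\qquad T=\binom{\Delta+H-1}{\Delta},\qquad N=2^T,\qquad L=T(T+1),\qquad \rho=T^4 .$$
Then $T=2^{\Theta(H^2)}$, $T\ge\Delta+1$ and $\rho\ge1000L$. For $0\le d\le\Delta$ and $0\le s\le H$, define
$$e(d,s)=(\Delta+1-d)\,4^{H+1-s},\qquad E=e(0,0)+3,\qquad K=\rho^{E+2},\qquad D_d=K^{d+1}.$$
Every $e(d,s)$ is at most $E-3$. For $d,s\ge1$, direct substitution gives
$$e(d-1,s)\ge e(d,s)+3,\qquad e(d,s-1)\ge e(d,s)+e(d-1,s)+3.\tag{2}$$

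A *history* $v$ is a sequence of at most $T$ elements of $[N]$, and $|v|$ is its length. There are at most $2^L$ histories, and we fix a total order on them. The *true history* at time $j$ is $\sigma_j=(z_1,\dots,z_j)$. By convention, the last entry of the empty history is $1$.

### 3.1 Links

A *link* with input $U$ and output $V$ is a matroid on the disjoint union $U\cup V$ in which $V$ is a basis. This is a linking system in the sense of Schrijver [19]. Its *cost* is
$$c(X,Y)=\operatorname{rank}(X\cup Y)-|Y|\qquad (X\subseteq U,\ Y\subseteq V).$$
The cost is nonnegative, and $c(\emptyset,\emptyset)=c(U,V)=0$.

For an indexed family of sets $(A_v)$ and a set $J$ of indices, write
$$A(J)=\bigcup_{v\in J}A_v,\qquad \omega(J)=\sum_{v\in J}|A_v|-|A(J)| .$$
So $\omega(J)$ measures the overlap among these sets.

**Lemma 3.2** (Link lemma). *Let $A_v\subseteq U$ and $B_v\subseteq V$ be two families with the same finite index set. Let $g,t$ be positive integers such that*

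- **(L1)** $\omega(J)\le g|J|/2$ *whenever* $|J|\le 2t$;
- **(L2)** $|V\setminus B(J)|\le gt/2$ *whenever* $|J|=t$.

*Then there is a link from $U$ to $V$ with the following properties.*

1. *If $|J|<t$, then $c(A(J),B(J))\le g|J|$.*
2. *If $a\subseteq A_v$, $b\subseteq B_v$ and $|a|=|b|$, then $c(X,Y)\ge|X\cap a|-|Y\cap b|$ for all $X,Y$.*

The rank function below adapts the construction of [4].

*Proof.* Let $F(J)=A(J)\cup B(J)$. For $S\subseteq U\cup V$ define
$$\varphi(S,J)=|S\cup F(J)|-\sum_{v\in J}(|A_v|-g)=|S\setminus F(J)|+|B(J)|+g|J|-\omega(J),$$
$$h(S)=\min\Big\{|V|,\ \min_{|J|<t}\varphi(S,J)\Big\}.$$
By (L1), $h(\emptyset)=0$. All marginals of $h$ are $0$ or $1$.

We show that $h$ is submodular. If $h(S)=|V|$ or $h(S')=|V|$, the inequality follows from monotonicity. Otherwise, let $J$ and $J'$ attain the minima for $S$ and $S'$. The first formula for $\varphi$ gives
$$\varphi(S,J)+\varphi(S',J')\ge\varphi(S\cup S',J\cup J')+\varphi(S\cap S',J\cap J').$$
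The last term is at least $h(S\cap S')$. If $|J\cup J'|<t$, the other term on the right is at least $h(S\cup S')$. If instead $t\le|J\cup J'|<2t$, then (L1) and (L2) show that it is at least
$$|V|-gt/2+g|J\cup J'|/2\ \ge\ |V|\ \ge\ h(S\cup S').$$
Hence $h$ is a matroid rank function.

For $|J|<t$ we have $\varphi(V,J)=|V|+g|J|-\omega(J)\ge|V|$, so $V$ is a basis. Property 1 follows from $h(F(J))\le\varphi(F(J),J)\le|B(J)|+g|J|$.

For property 2, let $I=a\cup(V\setminus b)$, which has size $|V|$. For $|J|<t$,
$$\varphi(I,J)-|V|=|a\setminus A(J)|-|b\setminus B(J)|+g|J|-\omega(J).$$
This is zero if $J=\emptyset$. It is nonnegative if $v\in J$, because then $b\subseteq B(J)$. In the remaining case it is at least
$$g|J|-\omega(J)-|A_v\cap A(J)|=g|J|-\omega(J+v)\ge g|J|-g(|J|+1)/2\ge0 .$$
So $I$ is independent. Therefore $h(X\cup Y)\ge|I\cap(X\cup Y)|=|X\cap a|+|Y|-|Y\cap b|$. ∎

### 3.2 Codes and Random Padding

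Our set families come from random labelings.

**Lemma 3.3.** *Let $k\ge1$ and $q\ge3$ satisfy $2\ln(kq)\le\rho$. There are maps $w_v:[k]\to\mathbb Z_q$, one for each history $v$, such that every set $J$ of histories satisfies the following.*

1. *Call $(v,i)\in J\times[k]$ a* clash *if $w_v(i)-w_u(i)\in\{-1,0,1\}$ for some $u\in J$ that precedes $v$. The number $\operatorname{cl}(J)$ of clashes is at most $|J|\,(18|J|k/q+2L)$.*
2. *If $|J|=\rho q$, then all but at most $4qL$ pairs in $[k]\times\mathbb Z_q$ have the form $(i,w_v(i))$ with $v\in J$.*

The proof is in Appendix A. Every pair $(k,q)$ that we use has $kq\le K^{\Delta+2}$, so $\ln(kq)=2^{O(H)}$ and the lemma applies. We fix one public labeling for each such pair.

A *code* of *width* $D$ on the time interval $[j_0,j]$ has two ingredients:

- a subset $A_v$ of a ground set, for each history $v$ with $j_0\le|v|\le j$;
- a *core* $a_v\subseteq A_v$ of size $D$, for each $v$ with $|v|=j$.

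The *true set* of the code is $A^*=A_{\sigma_{j_0}}\cup\dots\cup A_{\sigma_j}$. Its *true core* is $a^*=a_{\sigma_j}$. We use two kinds of codes, and neither depends on the players' inputs.

**Plain codes.** The plain code of width $D$ and alphabet size $q$ has ground set $[D]\times\mathbb Z_q$. Its sets are $A_v=\{(i,w_v(i)):i\in[D]\}$, and its cores are $a_v=A_v$.

**Padded codes.** Take an *inner* code $(A'_v,a'_v)$ of width $D'$, with ground set $U'$ and interval $[j_1,j]$. Let $j_0\le j_1$. The padded code with alphabet size $q$ has interval $[j_0,j]$ and ground set $[K]\times\mathbb Z_q\times U'$. We call $j_1$ its *split time*, and we call each set $\{(i,x)\}\times U'$ a *fiber*.

Let $\bar v=v$ if $|v|\le j_1$. Otherwise, let $\bar v$ be the prefix of $v$ of length $j_1$. The set $A_v$ consists of up to two parts:

- if $|v|\le j_1$, the *padding* $\ \bigcup_{i\in[K]}\{(i,w_v(i)+1)\}\times U'$;
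- if $|v|\ge j_1$, the *active part* $\ \bigcup_{i\in[K]}\{(i,w_{\bar v}(i))\}\times A'_v$.

The core is $a_v=\bigcup_i\{(i,w_{\bar v}(i))\}\times a'_v$, so the width is $KD'$.

Condition (L2) asks that a few output sets cover almost everything. The padding provides this coverage by itself, which leaves the inner code free to be very sparse. The next lemma, proved in Appendix B, makes this precise.

**Lemma 3.4.** *Consider a code whose width $D\ge\rho^2$ is a multiple of $\rho$. Let $q'$ be a positive integer, and put $g=D/\rho$ and $t=\rho q'$.*

1. *The sets of the code satisfy (L1) in each of these two cases:*
   - *The code is plain, with alphabet size $q\ge\rho^3q'$.*
   - *The code is padded, with alphabet size $q$. Its inner code is plain, with width $D'\ge\rho^2$ and alphabet size $q_0$. Moreover, $\rho^3q'\le q_0\le\rho^E$ and $q\ge\rho^3q'q_0$.*
2. *The sets of the code satisfy (L2) if its alphabet size is $q'$ and one of these two cases holds:*
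   - *The code is plain.*
   - *The code is padded, its split time is the end of its interval, and its fibers have size at most $D/\rho$.*

**Remark 3.1.** Padding has a price. In part 1, reading a padded code requires $q'\le\sqrt q$, so this can happen only about $\log\log n$ times in succession. The recursion below gets around this limit by giving each inner code a fresh alphabet.

### 3.3 A Recursive Construction

A *block* with input $U$ and output $V$ is a collection of links on a ground set that contains the disjoint sets $U$ and $V$. The outputs of the links partition the complement of $U$, and their inputs partition the complement of $V$.

The cost $c(S)$ of a set $S$ is the sum of the costs of its restrictions to the links. It is nonnegative, and it vanishes on the empty set and on the whole ground set.

**Definition 3.1.** Let $(A_v,a_v)$ be a code on $U$ and $(B_v,b_v)$ a code on $V$. A block *carries* the first code to the second with *leak* $\lambda$ if both of the following hold.

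- **(B1)** Some set $S$ has $S\cap U=A^*$, $S\cap V=B^*$ and $c(S)\le\lambda$.
- **(B2)** Every set $S$ has $c(S)\ge|S\cap a^*|-|S\cap b^*|$.

Two blocks can be put in series when the output code of the first is the input code of the second. The sets in (B1) agree on the shared elements, and the inequalities (B2) telescope. So the combined block satisfies the definition, and the leaks add.

For $1\le i\le H$, let $T(d,i)=\binom{d+i-1}{d}$. Then
$$T(0,i)=1,\qquad T(d,i)=\sum_{s=1}^iT(d-1,s),\qquad T(\Delta,H)=T.$$

**Theorem 3.5.** *Let $0\le d\le\Delta$, $1\le i\le H$ and $0\le j_0\le T-T(d,i)$. There is a block $\mathcal B(d,i,j_0)$ with at most $K^{2d+2}$ elements and the following properties.*

1. *Its input code is plain, with width $D_d$, alphabet size $\rho^E$ and interval $[j_0,j_0]$.*
2. *Its output code is plain, with width $D_d$, alphabet size $\rho^{e(d,i)}$ and interval $[j_0,\,j_0+T(d,i)]$.*
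3. *It carries the input code to the output code with leak $(2d+1)\,T(d,i)\,(T+1)\,D_d/\rho$.*
4. *Each link has a fixed input, output and owner. Its matroid is determined by its owner's pointer function.*

### 3.4 Proof of Theorem 3.5

We use induction on $d$. Put $g=D_d/\rho$.

**Base case.** Let $d=0$. Let $p$ be the function applied in step $j_0+1$ of the pointer chase. For each history $v$ of length $j_0$, let $v^+$ be $v$ extended by the image under $p$ of its last entry.

Let $(A_v)$ and $(B_v)$ be the input and output codes. We apply Lemma 3.2 to the families $A_v$ and $B_v\cup B_{v^+}$, indexed by the histories of length $j_0$. Take $t=\rho q'$, where $q'=\rho^{e(0,i)}$. Lemma 3.4 gives (L1), because $E\ge e(0,i)+3$. It gives (L2) for the sets $B_v$, and hence for their supersets $B_v\cup B_{v^+}$.

Now take $v=\sigma_{j_0}$, so that $v^+=\sigma_{j_0+1}$. Property 1 of Lemma 3.2 with $J=\{v\}$ gives (B1) with leak $g$. Property 2 with $a=a_v$ and $b=b_{v^+}$ gives (B2). The player who holds $p$ owns this link. It has at most $2K\rho^E\le K^2$ elements.

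**The stages.** Let $d\ge1$. For $s=1,\dots,i$, set $j_s=j_{s-1}+T(d-1,s)$ and $\mathcal B_s=\mathcal B(d-1,s,j_{s-1})$.

Pad the input and output codes of $\mathcal B_s$ using the same labeling, with alphabet size $\rho^{e(d,s-1)}$ and starting time $j_0$. This gives a code $\mathcal P_s$ on $[j_0,j_{s-1}]$ and a code $\mathcal Q_s$ on $[j_0,j_s]$. Both have split time $j_{s-1}$ and width $D_d$.

*Stage $s$* consists of disjoint copies of $\mathcal B_s$, one for each fiber. We claim that it carries $\mathcal P_s$ to $\mathcal Q_s$ with $K$ times the leak of $\mathcal B_s$.

Call a copy *full* if its fiber lies in the padding of one of $\sigma_{j_0},\dots,\sigma_{j_{s-1}}$. Call it *active* if its fiber is one of the $K$ fibers that hold the active part of $\sigma_{j_{s-1}}$.

For (B1), take all elements of each full copy. In each active copy that is not full, take the set given by (B1) for $\mathcal B_s$. Take nothing from the other copies. The resulting set meets the input and output in the true sets of $\mathcal P_s$ and $\mathcal Q_s$, and only active copies contribute to its cost.

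For (B2), add the inequalities (B2) of the $K$ active copies. The other copies have nonnegative cost. This proves the claim.

**Connecting the stages.** We insert $i+1$ further links:

- from the input code to $\mathcal P_1$;
- from $\mathcal Q_s$ to $\mathcal P_{s+1}$, for each $s<i$;
- from $\mathcal Q_i$ to the output code.

Each joins two codes of width $D_d$ on the same interval. We apply Lemma 3.2 to their sets with $t=\rho q'$, where $q'$ is the alphabet size of the target. It remains to check the hypotheses of Lemma 3.4.

Each target is either plain or some $\mathcal P_s$. The split time of $\mathcal P_s$ is the end of its interval, and its fibers have size $D_{d-1}\rho^E=D_d/\rho^2$. So (L2) holds.

The first link has a plain source, and $E\ge e(d,0)+3$, so (L1) holds for it. For the link that leaves $\mathcal Q_s$, the parameters are
$$q=\rho^{e(d,s-1)},\qquad q_0=\rho^{e(d-1,s)},\qquad q'=\rho^{e(d,s)}.$$
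Here (L1) follows from (2).

For each of these links, apply property 1 of Lemma 3.2 to the set of true histories in its interval. This set has size at most $T+1<t$, so (B1) holds with leak $(T+1)g$. Property 2, applied to the last true history, gives (B2). These links depend on neither player's input, and we assign them to Alice.

**Accounting.** Put the links and stages in series. Since $i+1\le2T(d,i)$, the total leak is at most
$$\Big(i+1+(2d-1)\sum_{s=1}^iT(d-1,s)\Big)(T+1)g\ \le\ (2d+1)\,T(d,i)\,(T+1)g .$$
The number of elements is at most $2D_d\rho^E+H\cdot K\rho^E\cdot K^{2d}\le K^{2d+2}$. ∎

## 4 Round Lower Bounds for Specific Problems

### 4.1 Matroid Intersection and Welfare Maximization

**Theorem 4.1.** *There is a constant $\gamma>0$ such that the following holds for all large $n$, with $\tau=(\log n)^{\gamma\log\log n}$. On ground sets of size $n$, every protocol with at most $\tau$ rounds for any of these problems communicates at least $2^\tau$ bits:*

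1. *deciding whether the ground set can be partitioned into an independent set of Alice's matroid and an independent set of Bob's;*
2. *computing the largest size of a common independent set of their matroids;*
3. *computing the optimal welfare, or an optimal allocation, for two matroid rank bidders;*
4. *computing the minimum of $f_A+f_B$, for submodular functions with values in $\{0,\dots,n\}$.*

*Proof.* Take the block $\mathcal B(\Delta,H,0)$. Write $D=D_\Delta$ and $g=D/\rho$.

*Reading the answer.* We append a final link, owned by Alice, from the output code to a new set $Z$ of size $D$. Put $B_v=Z$ if $v$ has length $T$ and its last entry is odd. Put $B_v=\emptyset$ for all other histories.

We apply Lemma 3.2 with $t=2\rho$. The output code has alphabet size $\rho^4$, so Lemma 3.4 with $q'=2$ gives (L1). Condition (L2) holds because $|Z|=gt/2$.

Let $R$ be the true set of the input code. It belongs to the empty history, so it is public. It equals the true core and has size $D$. Delete all other input elements, and let $G$ be the remaining ground set. For $S\subseteq G$ define
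$$\Phi(S)=|R\setminus S|+c(S)+|S\cap Z|,$$
where $c$ is the total cost of all links.

Suppose $z_T$ is even. Take the set from (B1), with no element of $Z$. By property 1 of Lemma 3.2, the final link costs at most $(T+1)g$. Hence
$$\min\Phi\le\big((2\Delta+1)T+1\big)(T+1)\,D/\rho\le D/2 .$$

Suppose $z_T$ is odd. Then (B2), together with property 2 of Lemma 3.2 for the final link, gives $c(S)\ge|S\cap R|-|S\cap Z|$. Hence $\Phi(S)\ge D$ for every $S$.

*Separating the owners.* Each element $x\notin R\cup Z$ is an output of one link and an input of another. If these two links have the same owner, replace $x$ in the second link by a new element $x'$. Give the other player a link with input $\{x\}$ and output $\{x'\}$ in which the two elements are parallel. This new link costs $1$ if $x\in S$ and $x'\notin S$, and it costs $0$ otherwise.

Adding an input element raises the cost of a link by $0$ or $1$. So changing the status of $x'$ to match that of $x$ never increases $\Phi$. The operation therefore preserves $\min\Phi$. Doing it for every such $x$ at most doubles $|G|$.

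*The two matroids.* The links of each player now have disjoint ground sets. Alice's matroid is the direct sum of her links. Bob's is the direct sum of his links, the free matroid on $Z$, and loops on $R$.

The outputs of the links partition $G\setminus R$, so
$$r_A(S)+r_B(S)=c(S)+|S\setminus R|+|S\cap Z|.$$
By (1), the welfare is $|G|-D+\min\Phi$. It equals $|G|$ if $z_T$ is odd, and it is at most $|G|-D/2$ if $z_T$ is even.

Each player can build their matroid without communicating. By the facts in Section 2, each of problems 1–3 reveals the parity of $z_T$. Evaluating an allocation takes at most two more rounds and $O(n)$ bits. For problem 4, take $f_A=r_A$ and $f_B(S)=r_B(S)+|G\setminus S|$.

*Parameters.* We have $|G|\le4K^{2\Delta+2}$, so $\log|G|=O(\Delta E\log\rho)=2^{O(H)}$. Given $n$, choose the largest $H$ for which $4K^{2\Delta+2}\le n$. Add elements that are free for Alice and loops for Bob until there are exactly $n$. Then $H=\Theta(\log\log n)$, and
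$$T=2^{\Theta(H^2)}=(\log n)^{\Theta(\log\log n)}.$$
By Theorem 2.1 with $N=2^T$, a protocol with at most $T-4$ rounds needs at least $2^{T/2}$ bits. The theorem follows for small enough $\gamma$. ∎

### 4.2 General Submodular Functions

With large values available, each pointer step needs only a few elements.

**Theorem 4.2.** *Let $n$ be large and let $1\le r\le n/(40\log n)$. Every $r$-round protocol that computes the minimum of $f_A+f_B$ for submodular functions on $n$ elements communicates at least $2^{n/(8r)}$ bits. This holds even if the values are integers of $O(r\log n)$ bits and the minimum is promised to be $0$ or $-1$.*

*Proof.* This proof uses new values of $T$ and $N$. Let
$$T=r+2,\qquad k=2\lfloor n/(2T)\rfloor,\qquad N=\binom{k}{k/2}.$$
Then $k\ge n/(4r)\ge10\log n$. Identify $[N]$ with the subsets of $[k]$ of size $k/2$, so that the odd numbers are the subsets containing $1$.

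The ground set has $T$ layers, each a copy of $[k]$. Any leftover elements have no effect on the functions. For a set $S$, let $S_j\subseteq[k]$ be its part in layer $j$, and let $S_0=z_0$.

Let $P_j$ be the pointer function for step $j$. Extend it to all subsets of $[k]$ by setting $P_j(X)=\emptyset$ when $|X|\ne k/2$. Define
$$h_j(X,Y)=|Y\,\triangle\,P_j(X)|-2\big(|X|-\tfrac k2\big)|Y|-k\big(|X|-\tfrac k2\big)^2 .$$
This function is submodular on the two layers, as its second differences show.

- For two elements of the second layer, the second difference is $0$.
- For one element from each layer, the first term contributes at most $2$ and the second contributes $-2$.
- For two elements of the first layer, the first term contributes at most $2k$ and the third contributes $-2k$.

Also, $|h_j|\le k+k^2+k^3/4\le k^3$. Put $W=4k^3$ and
$$f(S)=\sum_{j=1}^TW^{T+1-j}\,h_j(S_{j-1},S_j)-\mathbf 1[1\in S_T].$$
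Alice takes the terms with odd $j$, and Bob takes the rest.

If $S_j=z_j$ for all $j$, then $f(S)$ is $-1$ when $z_T$ is odd and $0$ when $z_T$ is even. Otherwise, let $j$ be the first index with $S_j\ne z_j$. The terms before $j$ vanish, and $h_j(S_{j-1},S_j)\ge1$. Hence
$$f(S)\ge W^{T+1-j}\Big(1-\frac{k^3}{W-1}\Big)-1>0 .$$
So the minimum determines the parity of $z_T$.

Finally, $N\ge2^k/(k+1)$ and $T\le n\le2^{k/10}$. Theorem 2.1 therefore gives a lower bound of $2^{k/2}\ge2^{n/(8r)}$ bits. ∎

Jiang [14] minimizes any submodular function with $O(n\log n)$ calls to a separation oracle, when running time is unrestricted. Each call needs the function's values on one chain of sets. Alice can run this algorithm and ask Bob for his values on each chain. Together with Theorem 4.2, this gives the following.

**Corollary 4.3.** *For submodular functions whose values are integers of polynomial bit length, two-party minimization with polynomial communication has round complexity between $\Omega(n/\log n)$ and $O(n\log n)$.*

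**Algorithms with stronger oracles.** Consider an algorithm that accesses the two functions through separate oracles of any kind, such as demand, minimization or projection oracles. Suppose each round has polynomially many queries, and that queries and answers have polynomial length. Alice can simulate such a round with two messages. So the round bounds of Theorems 4.1 and 4.2 apply to every algorithm of this kind.

In particular, by Theorem 4.1, no such algorithm can minimize a sum of two $[0,1]$-valued submodular functions to additive error $\varepsilon$ in $\operatorname{polylog}(n/\varepsilon)$ rounds.

## 5 Conclusion and Future Work

We determined the round complexity of two-party submodular minimization up to a factor of $O(\log^2n)$. We also showed that polylogarithmically many rounds do not suffice for matroid intersection.

The main remaining question is whether matroid intersection needs polynomially many rounds. Our construction does not show this, because reading a padded code costs a square root of the alphabet size. A protocol with $n^{o(1)}$ rounds would separate general communication from rank queries, by [8]. It is also open whether $r$ rounds and $2^{\tilde O(n/r)}$ bits suffice for general submodular functions, for every $r$.

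## A Random Labelings: Proof of Lemma 3.3

Choose all values $w_v(i)$ independently and uniformly from $\mathbb Z_q$.

*Part 1.* Fix $J$ with $|J|=m\ge1$, and reveal its values in the order of the histories. Given the past, each of the $mk$ pairs is a clash with probability at most $3m/q$. Let $x=\lceil m(18mk/q+2L)\rceil$. Then
$$\Pr[\operatorname{cl}(J)\ge x]\le\binom{mk}{x}\Big(\frac{3m}{q}\Big)^x\le\Big(\frac{3\mathrm e\,m^2k}{qx}\Big)^x\le2^{-x}\le2^{-2mL}.$$
There are at most $2^{mL}$ sets $J$ of size $m$. So part 1 fails with probability at most $\sum_{m\ge1}2^{-mL}<1/2$.

*Part 2.* Let $z=4qL$. Fix $J$ of size $\rho q$. Fix also a set of $z$ pairs, and let $z_i$ be the number of them with first coordinate $i$. The probability that $J$ misses all these pairs is
$$\prod_i(1-z_i/q)^{\rho q}\le \mathrm e^{-z\rho}.$$
There are at most $(kq)^z\le \mathrm e^{z\rho/2}$ choices of the pairs, and at most $2^{L\rho q}\le \mathrm e^{z\rho/4}$ choices of $J$. So part 2 fails with probability at most $\mathrm e^{-z\rho/4}<1/2$.

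Both parts therefore hold for some choice of the maps. ∎

## B Overlap and Coverage: Proof of Lemma 3.4

*Part 1, plain codes.* Let $|J|\le2t=2\rho q'$. Every element of $A_v$ that also lies in an earlier set of $J$ gives a clash. By Lemma 3.3 and $D\ge\rho^2$,
$$\omega(J)\le\operatorname{cl}(J)\le|J|\Big(\frac{36\rho q'D}{q}+2L\Big)\le|J|\,(36+2L)\,\frac{D}{\rho^2}.\tag{3}$$
This is at most $g|J|/2$, because $\rho\ge1000L$.

*Part 1, padded codes.* Let $|J|\le2\rho q'$. Put $\bar J=\{\bar v:v\in J\}$, and for $u\in\bar J$ put $J_u=\{v\in J:\bar v=u\}$. Then
$$\omega(J)=\sum_{u\in\bar J}\omega(J_u)+\Big(\sum_{u\in\bar J}|A(J_u)|-|A(J)|\Big).\tag{4}$$

Consider the first sum. If $|u|$ is smaller than the split time, then $J_u=\{u\}$ and $\omega(J_u)=0$. Otherwise, the active parts of all members of $J_u$ lie in the same $K$ fibers. Only $u$ itself can have padding, and its padding lies in other fibers. So $\omega(J_u)$ is $K$ times the overlap of $J_u$ in the inner code. Applying (3) to the inner code and using $KD'=D$, we see that the first sum is at most $|J|(36+2L)D/\rho^2$.

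Now consider the bracket in (4). It counts, over all $u\in\bar J$, the elements of $A(J_u)$ that lie in $A(J_{u'})$ for some earlier $u'\in\bar J$. The elements of $A(J_u)$ with first coordinate $i$ lie in the two fibers $(i,w_u(i))$ and $(i,w_u(i)+1)$. They can be counted only if $(u,i)$ is a clash of $\bar J$.

Each fiber has size $D'q_0\le D'\rho^E=D/\rho^2$. Using $q\ge\rho^3q'q_0$, the bracket is at most
$$2D'q_0\operatorname{cl}(\bar J)\le2D'q_0\,|J|\Big(\frac{36\rho q'K}{q}+2L\Big)\le|J|\,(72+4L)\,\frac{D}{\rho^2}.$$
Altogether, $\omega(J)\le|J|(108+6L)D/\rho^2\le g|J|/2$.

*Part 2.* Let $|J|=\rho q'$. For a plain code, Lemma 3.3 leaves at most $4q'L$ elements uncovered.

For a padded code whose split time is the end of its interval, every member of $J$ has padding. Adding $1$ to every label permutes the fibers, so Lemma 3.3 shows that the paddings cover all but at most $4q'L$ fibers.

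In both cases, the number of uncovered elements is at most
$$4q'L\cdot D/\rho\ \le\ q'D/2\ =\ gt/2 .$$
∎
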